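\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\dyck}{\mathsf{dyck}}
\newcommand{\gap}{\mathsf{gap}}
\newcommand{\core}{\mathsf{core}}
\newcommand{\dist}{\mathsf{dist}}
\newcommand{\ED}{\mathsf{ED}}
\newcommand{\hgt}{\mathsf{ht}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\dd}{\mathinner{.\,.}}
\newcommand{\rev}[1]{\overline{#1}}

\title{An Approximation Scheme for Dyck Edit Distance\\ in $O(n)+d^{1+o(1)}$ Time and with Subpolynomial Update Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

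\begin{document}
\maketitle

\begin{abstract}
The Dyck edit distance $d$ of a sequence of $n$ parentheses is the least number of insertions, deletions, and substitutions that make it well-parenthesized. Das, Kociumaka, and Saha approximated $d$ within a constant factor in $\tilde O(n^{1.971})$ time. We give a randomized $(1+o(1))$-approximation that runs in $O(n)+d^{1+o(1)}$ time, for any number of parenthesis types. This is linear, and hence optimal, whenever $d\le n^{1-\Omega(1)}$.

The linear term pays only for a simple preprocessing, which can be kept up to date as the input changes. We therefore also maintain a $(1+o(1))$-approximation under insertions, deletions, and substitutions in $n^{o(1)}$ worst-case time per update. The ratio previously known for this update time was $n^{o(1)}$.
\end{abstract}

\section{Introduction}
Given a sequence $x$ of $n$ parentheses of several types, the \emph{Dyck edit distance} $d=\dyck(x)$ counts the edits needed to make $x$ well-parenthesized. It measures the damage to nested data, such as a program or an XML document. Computing it exactly is unlikely to be faster than multiplying matrices~\cite{ABW}. For small distances, a line of work~\cite{BO,FGKKPS,dG} has reached the running time $O(n)+\tilde O(d^3)$.

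Saha~\cite{Saha} reduced the problem to string edit distance at a logarithmic loss in the ratio, and Kouck\'y and Saks~\cite{KS} gave a deterministic reduction. Das, Kociumaka, and Saha~\cite{DKS} obtained the first constant ratio in truly subquadratic time, namely $\tilde O(n^{1.971})$. They also obtained ratio $1+\epsilon$ in $\tilde O(n^2/\epsilon)$ time and ratio $3+\epsilon$ in $\tilde O(nd/\epsilon)$ time. For a changing input, Das, Gilbert, Hajiaghayi, Kociumaka, and Saha~\cite{DGHKS} maintain an $n^{o(1)}$-approximation in $n^{o(1)}$ time per update.

More is known for string edit distance. Andoni and Nosatzki~\cite{AN} achieve a constant ratio in $n^{1+\delta}$ time. Mao and Rubinstein~\cite{MR} gave an approximation scheme in slightly subquadratic time, and a recent preprint of OpenAI~\cite{OAI} gives one in $n^{1+o(1)}$ time. For preprocessed or dynamic strings, the algorithms of~\cite{BCFN,KMS} take time almost linear in the distance and have ratio $n^{o(1)}$. Through the reductions above, none of these gives a constant ratio for Dyck edit distance.

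\paragraph{Contributions.} We work on a word RAM, with parenthesis types given as integers of $O(\log n)$ bits.

\begin{theorem}\label{thm:static}
There is a randomized algorithm that, given a sequence $x$ of $n$ parentheses with $\dyck(x)=d$, with high probability runs in $O(n)+d^{1+o(1)}$ time and returns a value between $d$ and $(1+1/\log\log n)\,d$.
\end{theorem}

\begin{theorem}\label{thm:dynamic}
A sequence $x$ of at most $n$ parentheses, initially empty, can be maintained under insertions, deletions, and substitutions in $n^{o(1)}$ worst-case time per update. With high probability, after each of polynomially many updates the algorithm reports a value between $\dyck(x)$ and $(1+1/\log\log n)\,\dyck(x)$.
\end{theorem}

Theorem~\ref{thm:static} improves both the ratio and the running time of the main theorem of~\cite{DKS}. Its linear term is necessary, since any approximation must tell $d=0$ from $d=1$.

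\paragraph{Discussion and open problems.}
The $o(1)$ terms decay slowly, and our algorithms return an estimate rather than a list of edits. We do not obtain a deterministic algorithm. We also leave open the question of~\cite{DKS} about a constant ratio for RNA folding in subquadratic time: our proofs rely on heights, which that problem lacks.

\subsection{Technical Overview}
\paragraph{Almost straight recursions.}
An alignment of two words is described by a recursion that halves the first word and chooses where to cut the second. At most scales, an optimal alignment advances at a nearly constant rate. Mao and Rubinstein~\cite{MR}, followed by~\cite{OAI}, use this fact to sample subproblems. Three further ideas come from~\cite{OAI}: measuring the rate against averaged preliminary estimates, using online learning to keep errors from accumulating over the scales, and counting separately the calls that descend the tree and those that go back one round.

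Section~\ref{sec:rec} proves a general form of this method from scratch. Our version uses samples only to \emph{select} a solution, which is then evaluated in full, so every estimate is an upper bound. Each call is charged to the estimated \emph{cost} of its subproblem rather than to its length. Section~\ref{sec:peak} applies the method to words with one peak, in time almost linear in the distance.

\paragraph{From one peak to many.}
We place neutral \emph{tokens} in $x$ so that every height-balanced factor holds enough tokens to pay for its own repair. Tokens replace length as the measure of size. Section~\ref{sec:two} aligns two words with tokens, assuming that their factors can already be evaluated. Section~\ref{sec:all} uses this to evaluate factors with $n^{\Theta(1/\log\log n)}$ times more tokens. Errors thus accumulate only $O(\log\log n)$ times, however deep the nesting is. The final error is $o(1)$ times the sum of $d$ and the number of tokens. We start with $O(d\log n)$ tokens and use the algorithm itself to reduce their number to $O(d)$.

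\section{Preliminaries}\label{sec:prelim}
We write $w(a\dd b]$ for the factor of $w$ between \emph{positions} $a$ and $b$, where $0\le a\le b\le|w|$. The word $\rev w$ is $w$ reversed, with every parenthesis flipped.

An \emph{alignment} is a non-crossing matching $\M$ of the letters of $w$. An unmatched letter costs $1$. A pair costs $0$ if it is an opening parenthesis followed by the closing one of the same type, $2$ if it is a closing one followed by an opening one, and $1$ otherwise. The least total cost is $\dyck(w)$; see~\cite[Section 2]{DKS}. The \emph{depth} $H(a)$ is the number of pairs straddling position $a$. For a factor $u$, let $\partial(u)$ count the pairs with exactly one letter in $u$.

The \emph{height} $h(a)$ is the number of opening minus the number of closing parentheses in $w(0\dd a]$. Put $\gap(w)=h(0)+h(|w|)-2\min_a h(a)$. An edit changes the gap by at most $2$, so
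\begin{equation}\label{eq:gap}
|h(|w|)|\le\gap(w)\le2\,\dyck(w).
\end{equation}
A word is \emph{balanced} if its gap is $0$; types play no role in this notion. A word is \emph{plain} if it consists of $i\ge0$ closing parentheses followed by $j\ge 0$ opening ones, and then its distance is $\lceil i/2\rceil+\lceil j/2\rceil$. Deleting the maximal balanced factors of $w$ leaves a plain word $\core(w)$ of length $\gap(w)$.

\begin{lemma}\label{lem:pack}
An alignment of cost $c$ satisfies $|H-h|\le4c$. If $w_1,w_2,\ldots$ are disjoint balanced factors of $w$, then $\sum_i\partial(w_i)\le4\,\dyck(w)$ in an optimal alignment, and $\sum_i\dyck(w_i)\le6\,\dyck(w)$.
\end{lemma}
\begin{proof}
Let $e(u)$ count the letters of $u$ that are not in pairs of cost $0$, so $e(w)\le 2c$. The total variation of $H-h$ over $u$ is at most $2e(u)$, which gives the first claim. The formula for $\gap(u)$, applied to $H$ instead of $h$, gives $\partial(u)$. Hence $\partial(w_i)\le2e(w_i)$. Keeping only the pairs of cost $0$ inside $w_i$ shows that $\dyck(w_i)\le e(w_i)+\partial(w_i)$.
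\end{proof}

\begin{lemma}\label{lem:remove}
An alignment of $uwv$ of cost $c$ yields an alignment of $uv$ of cost at most $c+\dyck(w)$, in which $\partial$ has not increased for any factor of $u$ or of $v$. In particular, $|\dyck(uwv)-\dyck(uv)|\le\dyck(w)$.
\end{lemma}
\begin{proof}
First edit $w$ into a Dyck word. Each edit raises the cost by at most $1$ and creates no pair. Then repeatedly remove from $w$ two adjacent letters $a\rev a$ with $a$ opening. If each had a partner elsewhere, pair the two partners. This creates no crossing and does not increase $\partial$.

A removal does not raise the cost. If only one of the two letters was matched, the other paid $1$, and now the abandoned partner pays $1$. If both had partners elsewhere, then the two old pairs cannot both have cost $0$, as they would cross. If the new pair costs $2$, its left letter is closing and its right letter is opening, and then neither old pair had cost $0$.

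Finally, $\dyck(uwv)\le\dyck(uv)+\dyck(w)$ follows by taking a union of alignments.
\end{proof}

\begin{fact}[{\cite[Section 2]{DKS}}]\label{fct:tri}
All words $u,v,w$ satisfy $\dyck(uv)\le\dyck(u\rev w w v)$.
\end{fact}

\begin{lemma}\label{lem:ends}
If $C$ consists of closing and $C'$ of opening parentheses, then $\dyck(CwC')$ differs from $\dyck(w)+(|C|+|C'|)/2$ by at most $1$.
\end{lemma}
\begin{proof}
The upper bound is clear. For the lower bound, take an optimal alignment without pairs of cost $2$, and suppose that $t$ letters of $w$ are matched outside $w$. These letters and the letters of $C$ and $C'$ cost at least $1/2$ each. The $t$ letters form a plain word, and no pair inside $w$ encloses any of them. So they can be aligned among themselves at cost at most $t/2+1$.
\end{proof}

\paragraph{Parameters.} We assume that $n$ is large, and put
\[L=\lceil3\log n\rceil,\quad \ell=\lceil\log L\rceil,\quad m=\lceil\sqrt\ell\,\rceil,\quad B=2^m,\quad\eta=\ell^{-4}.\]
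Thus $\ell^{O(1)}\le B^{o(1)}$ and $B^{O(1)}\le L^{o(1)}$. We write $f\lesssim g$ for $f\le\ell^{O(1)}g$.

\paragraph{Access and estimators.}
A word is \emph{accessible} if we have the list of its maximal runs of opening and of closing parentheses, and can obtain in polylogarithmic time its letters and the Karp--Rabin fingerprints~\cite{KR} of $w$ and $\rev w$ for any factor $w$. A concatenation of factors of an accessible word can be made accessible in time near-linear in their total number of runs. We analyze all algorithms as if fingerprints never collided; with high probability, no collision occurs.

An \emph{$A$-estimator} of an integer function $E\ge 0$ is a random function $\hat E$ with $E\le\hat E\le AE$, together with a procedure. Given an argument and a \emph{budget} $k\ge1$, the procedure returns $\hat E$ or correctly reports that $E>k$. Its \emph{overhead} is $\Gamma$ if it takes at most $k\Gamma$ time. Estimates are rounded down to integers. Random choices are made on first use and stored. Our guarantees fail with probability $2^{-\Omega(L^2)}$ per argument, so we may assume that they hold on all $2^{O(L)}$ arguments at once.

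We need two analytic tools. The first is a form of the multiscale deviation bounds of~\cite{MR,OAI}.

\begin{lemma}\label{lem:dev}
Consider a rooted tree of depth at most $L$ with weights $\omega\ge0$, where each inner weight is the sum of the children's weights. Suppose that $|f|\le\omega$ and that $f(v)\le\xi\omega(v)+\sum_c f(c)$ for each inner vertex $v$ with children $c$, where $\xi\ge0$. Define the \emph{deviation} of $f$ at $v$ as $\sum_c|f(c)-f(v)\omega(c)/\omega(v)|$, or as $0$ if $\omega(v)=0$. Then the deviations sum to at most $2\sqrt{L+\xi L^2}\cdot\omega(\mathrm{root})$.
\end{lemma}
\begin{proof}
Walk from the root for $L$ steps, choosing children in proportion to $\omega$ and staying put at leaves. Let $\zeta_j\in[0,2]$ be the value of $1+f/\omega$ after $j$ steps. Each step has conditional drift at least $-\xi$, so $\Ex(\zeta_{j+1}-\zeta_j)^2\le\Ex\zeta_{j+1}^2-\Ex\zeta_j^2+4\xi$. These terms sum to at most $4+4\xi L$. The deviations sum to $\omega(\mathrm{root})\sum_j\Ex|\zeta_{j+1}-\zeta_j|$, and Cauchy--Schwarz finishes the proof.
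\end{proof}

The second is optimistic exponential weighting~\cite{RS} with the correction term used in~\cite{SL}.

\begin{lemma}\label{lem:exp}
Let $g_0=0$, let $g_1,\ldots,g_T\colon\mathcal A\to[-\Delta,\Delta]$, and let $0<\nu\le1/(4\Delta)$. Put $S_t=\sum_{s=1}^t(g_s+\nu(g_s-g_{s-1})^2)$. Draw $a_t\in\mathcal A$ with probability proportional to $\exp(-\nu(S_{t-1}+g_{t-1}))$. Then $\sum_t\Ex g_t(a_t)\le S_T(a)+\nu^{-1}\ln|\mathcal A|$ for every $a\in\mathcal A$.
\end{lemma}
\begin{proof}
Let $\Psi_t=\ln\sum_a e^{-\nu S_t(a)}$ and $\Psi_t'=\ln\sum_a e^{-\nu(S_{t-1}(a)+g_{t-1}(a))}$. Since $e^{-z-z^2}\le1-z$ for $|z|\le\frac12$, we have $\Psi_t-\Psi'_t\le-\nu\Ex(g_t-g_{t-1})(a_t)$. Jensen's inequality gives $\Psi_{t-1}-\Psi_t'\ge\nu\Ex g_{t-1}(a_t)$. Hence $\nu\sum_t\Ex g_t(a_t)\le\Psi_0-\Psi_T\le\ln|\mathcal A|+\nu S_T(a)$.
\end{proof}
Computing these probabilities to $L^2$ bits has a negligible effect on our bounds.

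\section{Evaluating Almost Straight Recursions}\label{sec:rec}
Put $\sigma=B^{-3}$, $\theta=B^{-7}$, $Z=2^{\ell^3}$, and $\chi=2^{\ell^{-1/3}}$.

Consider a complete binary tree of height at most $L$. Each node has a set of \emph{states} with a pseudometric $\dist$, and $\hgt(q)$ denotes the height of the node of $q$. A state $q$ has an unknown \emph{value} $E(q)\ge0$, a known upper bound $U(q)\ge E(q)$, and a known \emph{weight} $W(q)\ge1$. States of the same node satisfy
\[|E(q)-E(q')|\le\dist(q,q'),\qquad |W(q)-W(q')|\le2\,\dist(q,q')+W(q)/L.\]
They are \emph{neighbors} if $\dist(q,q')\le\sigma\min(W(q),W(q'))$. Let $N(q)\ni q$ be the set of neighbors of $q$, and let $N^2(q)=N(N(q))$.

A state $q$ has a list of \emph{splits}. A split consists of a \emph{fee} $c\ge0$ and states $q_1,q_2$ of the two child nodes, with $E(q)\le c+E(q_1)+E(q_2)$. An \emph{expansion} of $q$ is a complete tree of splits of depth $m$. It has leaves $w_1,\ldots,w_B$, and its fee is the sum of the fees of its splits. Some expansions are designated as \emph{straight}.

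\begin{definition}\label{def:sys}
These data form a \emph{system} if the following conditions hold.
\begin{enumerate}[label=(S\arabic*)]
\item Each state $q$ has at most $Z$ neighbors and at most $Z$ splits. The states in its splits have weight at most $ZW(q)$.
\item In a straight expansion of $q$, we have $U\le W$ at $q$ and at all leaves, each split has fee at most $W(q)/B^2$, and $\sum_iW(w_i)\le(1+1/B)W(q)$.
\item Each straight expansion has real \emph{coordinates} $y_0,\ldots,y_B$ with the following property. Take straight expansions of $q$ and $q'$, and put $W=W(q)$, $D=\dist(q,q')$, and $e_i=|y_i-y_i'|+\theta W$. If $D\le5\sigma W$, then
\[e_i\lesssim D+\theta W,\qquad e_i\lesssim e_{i-1}+D\cdot W(w_i)/W,\qquad \dist(w_i,w_i')\lesssim e_{i-1}+e_i.\]
The last bound may have an extra term $D$ if $i\in\{1,B\}$ and $W(w_i)\le W/B$.
\end{enumerate}
\end{definition}

A \emph{plan} for $q$ is a tree grown from $q$ by repeatedly expanding states that satisfy $U\le W$. Its \emph{price} is the sum of its fees and of the bounds $U$ at its unexpanded states. A plan is \emph{$\Omega$-good} if two conditions hold. At each height, the states with a straight expansion in the plan have total weight at most $\Omega$. All other expanded states together have weight at most $L\Omega/B$.

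The \emph{basic operations} on a state are computing $U$ and $W$, listing its splits and neighbors, testing one of its expansions for straightness, and computing distances between nearby states.

\begin{proposition}\label{prp:rec}
Suppose that basic operations on any state $q$ of a system take $W(q)\chi^{\hgt(q)}\Gamma$ time. Then, given $q$, we can compute a number $V\ge E(q)$ in $W(q)\chi^{\hgt(q)}\Gamma\, 2^{L/\ell^5}$ time. If $q$ has an $\Omega$-good plan of price $\Pi$, then $V\le(1+1/L)(\Pi+\Omega/\ell^{12})$ with probability $1-2^{-\Omega(L^2)}$.
\end{proposition}

\subsection{The Algorithm}
Put $T=\lceil L/\ell^{10}\rceil$, $\lambda=\ell^{25}$, and $\rho=\ell^{-85}$. The \emph{level} of $q$ is $j=\lfloor\hgt(q)/m\rfloor$. Let $\rho_j=(1+(j\bmod\lambda))\rho\le\ell^{-60}$. We define tables $G_t$ and $V_t$ for rounds $0\le t\le T$, starting with $G_0=V_0=U$. Entries are evaluated on demand, and each has its own random choices.

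\paragraph{The table $G_t$.}
Fix a state $p$ and put $W=W(p)$. For each $q\in N^2(p)$ that has a straight expansion, fix one and call it a \emph{candidate}. Let $W_i$ be the largest weight of the $i$th leaf of a candidate. Call $i$ \emph{heavy} if $W_i\ge W/B^2$, and, in case $i\in\{1,B\}$, also $W_i\ge2W/B$.

For each heavy $i$, greedily choose a maximal set of $i$th leaves, called \emph{centers}, at pairwise distances above $\sigma W_i/4$. Let $\hat w_i$ be the center closest to $w_i$. The \emph{score} of a candidate is
\[\dist(p,q)+\text{fee}+\sum_{i\text{ not heavy}}U(w_i)+\sum_{i\text{ heavy}}\dist(w_i,\hat w_i)+\sum_{i\text{ heavy}}G_t(\hat w_i).\]
Sample $\ell^{175}$ heavy indices independently, with probabilities proportional to $W_i$, and evaluate $G_t$ at all their centers. Importance weighting gives an unbiased estimate of the last sum for every candidate. Select a candidate of least estimated score, and compute its true score.

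Define $G_t(p)$ as the minimum of this score (if there is a candidate), of $G_{t-1}(p)$, and of $V_{t-1}(q)+\dist(p,q)$ over $q\in N^2(p)$.

\paragraph{The table $V_t$.}
Define $V_t(q)$ as the minimum of the following: $V_{t-1}(q)$; $G_t(q)$; the values $\text{fee}+\sum_iV_{t-1}(w_i)$ over all expansions of $q$; and, if $q$ has a straight expansion, the number $X_t(q)$ defined next.

Let $q$ have level $j$, and put $W=W(q)$. Consider only the states and splits that occur in straight expansions of $q$; the following quantities are private to $q$. Let $\mathcal B_i$ be the set of $i$th leaves, and let $W_i$ be their largest weight. For $t\ge1$ and $w\in\mathcal B_i$, put
\begin{gather*}
F_t(i)=\max_{p\in N(\mathcal B_i)}G_t(p),\qquad\Delta_i=\rho_{j-1}W_i+2W/B^2,\\
X_t(w)=V_t(w),\qquad Y_t(w)=\max(V_t(w),F_t(i)-\Delta_i).
\end{gather*}
For a non-leaf state $p$, let $F_t(p)$, $\Delta_p$, and $W_p$ be the sums of $F_t(i)$, $\Delta_i$, and $W_i$ over the leaf indices below $p$. For a split $a=(c,p_1,p_2)$ of $p$, put
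\[g_t(a)=c+Y_t(p_1)+Y_t(p_2)-F_t(p).\]
In round $t$, draw a split $(c,p_1,p_2)$ of $p$ by Lemma~\ref{lem:exp} with $\nu=\ell^{-30}/\Delta_p$. Starting from $X_0(p)=\infty$, set
\[X_t(p)=\min\bigl(X_{t-1}(p),\,c+X_t(p_1)+X_t(p_2)\bigr).\]
Define $Y_t(p)$ by the same rule with the same draws. The draw in round $t$ uses only earlier rounds.

All tables are non-increasing in $t$. By induction, $E\le V_t\le G_t\le U$ and $E\le X_t\le Y_t$. The raised values $Y_t$ make the losses of all splits nearly equal, which keeps the regret small.

\subsection{Correctness}
Fix a straight expansion of $q$ with leaves $w_i^*$ and fee $c$, and use the notation from the definition of $V_t(q)$. Put
\[\Phi_t(q)=\max_{p\in N^2(q)}G_t(p),\qquad R_t(q)=\max\bigl(V_t(q),\,\Phi_t(q)-\rho_jW(q)\bigr).\]
These two definitions make sense for every state of level $j$.

\begin{lemma}\label{lem:coarse}
For each $t\ge1$, with probability at least $1-L^{-2}$, we have $\Phi_t(q)\le\sum_iF_t(i)+\rho W/2$.
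\end{lemma}
\begin{proof}
Fix $p\in N^2(q)$, and in this proof let $W_i$ refer to $p$. By (S3), the $i$th leaves of straight expansions of states in $N^2(p)$ are at distances $\lesssim\sigma W$. Hence $\sum_iW_i\le2W$, and for heavy $i$ these leaves all have weight at least $W_i/2$.

By (S2), $0\le G_t(\hat w_i)\le W_i$. So Hoeffding's inequality shows that an estimated score is within $\rho W/8$ of the true one, except with probability $e^{-\Omega(\ell^5)}$. Take a union bound over at most $Z^4$ choices of $p$ and a candidate.

Now consider the candidate of $q$, with leaves $w_i$. By (S3), $\dist(w_i,w_i^*)\lesssim\theta W$. For heavy $i$ this gives $\dist(\hat w_i,w_i^*)\le\sigma W_i/2$. Thus $\hat w_i\in N(w_i^*)$, and $G_t(\hat w_i)\le F_t(i)$. All other terms of its score add up to $O(W/B)\le\rho W/4$.
\end{proof}

\begin{lemma}\label{lem:learn}
We have $\Ex\sum_{t=1}^TY_t(q)\le Tc+\sum_i\Ex\sum_{t=1}^TR_t(w_i^*)+O(\ell^{-26})W$.
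\end{lemma}
\begin{proof}
For $t\ge1$, the definition of $G_t$ and (S2) give $F_t(i)\le2W_i$.

We first check that $Y_t(w_i^*)\le R_t(w_i^*)$. If $W_i<W/B^2$, then $F_t(i)\le\Delta_i$, so $Y_t(w_i^*)=V_t(w_i^*)$. Otherwise (S3) gives $\mathcal B_i\subseteq N(w_i^*)$. Then $F_t(i)\le\Phi_t(w_i^*)$, while $\Delta_i\ge\rho_{j-1}W(w_i^*)$.

At a leaf we have $F_t(i)-\Delta_i\le Y_t(w)\le F_t(i)$. Fees are at most $W/B^2$ and $F_t$ is non-increasing, so induction gives $|g_t(a)|\le\Delta_p$ for every split $a$ of $p$. The sequence $g_t(a)$ is a difference of two nonnegative non-increasing sequences. Its total variation, including the step from $g_0=0$, is therefore at most $4W_p+2\Delta_p$. Hence
\[\sum_t(g_t(a)-g_{t-1}(a))^2\le2\Delta_p(4W_p+2\Delta_p).\]

The functions $g_t$ do not depend on the draws at $p$. By Lemma~\ref{lem:exp}, every split $(c',p_1,p_2)$ of $p$ satisfies
\[\Ex\sum_tY_t(p)\le\Ex\sum_t\bigl(c'+Y_t(p_1)+Y_t(p_2)\bigr)+\ell^{33}\Delta_p+\ell^{-30}(8W_p+4\Delta_p).\]
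By (S2) and (S3), $\sum_iW_i\le(1+2/B)W$. Consequently,
\begin{equation}\label{eq:delta}
\textstyle\sum_i\Delta_i\le(\rho_{j-1}+\rho/2)W\le2\ell^{-60}W.
\end{equation}
Each of the $m$ layers of the fixed expansion thus contributes an error of $O(\ell^{-27})W$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:rec}: accuracy]
Let $\Sigma(q)=\Ex\sum_{t=1}^TR_t(q)$. For $p\in N^2(q)$, we have $G_t(p)\le V_{t-1}(q)+3\sigma W(q)$. Hence every state satisfies
\begin{equation}\label{eq:lag}
R_t(q)\le V_{t-1}(q)\le U(q).
\end{equation}
In particular, $\Sigma(q)\le TU(q)$ at the unexpanded states of the plan. For an expanded state $q$ of level $j$, we bound the \emph{excess} $\Sigma(q)-Tc-\sum_i\Sigma(w_i^*)$.
\begin{itemize}
\item For any expansion, $V_t(q)\le c+\sum_iV_{t-1}(w_i^*)$. Together with \eqref{eq:lag}, this is a delay of two rounds, so the excess is at most $2U(q)\le2W(q)$.
\item Suppose that the expansion is straight and $\lambda\nmid j$, so $\rho_j=\rho_{j-1}+\rho$. We always have $Y_t(q)\ge V_t(q)$ and $Y_t(q)\ge\sum_i(F_t(i)-\Delta_i)$. By Lemma~\ref{lem:coarse} and \eqref{eq:delta}, $R_t(q)\le Y_t(q)$ except with probability $L^{-2}$. In the exceptional event, $R_t(q)\le W(q)$. By Lemma~\ref{lem:learn}, the excess is $O(\ell^{-26})W(q)$.
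\end{itemize}
At most $L/\lambda$ positive levels are divisible by $\lambda$. Summing over the plan gives $\Sigma(q)\le T\Pi+O(L\Omega/\ell^{25})$ at its root. Since $V_T\le V_t\le R_t$, we get $\Ex V_T(q)\le\Pi+\Omega/\ell^{12}$.

By Markov's inequality, $V_T(q)\le(1+1/L)\Ex V_T(q)$ with probability at least $1/(L+1)$. We return the minimum of $L^3$ independent copies.
\end{proof}

\subsection{Running Time Analysis}
\begin{proof}[Proof of Proposition~\ref{prp:rec}: time]
We first count the centers of a heavy index $i$, using (S3). Over all candidates, $y_{i-1}$ lies in an interval of length $\lesssim\sigma W$. Cut it into pieces of length $\sigma W_i/\ell^{C}$, for a large constant $C$. Within one piece, $y_i$ lies in an interval of length $\lesssim\sigma W_i$, which we cut in the same way. Two leaves that share both pieces are within distance $\sigma W_i/4$. So there are $\lesssim W/W_i$ centers, and their total weight is $\lesssim W$.

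Evaluating $G_t(q)$ and $V_t(q)$ therefore reads entries of round $t$, one level lower, of total weight $\lesssim W(q)$. It also reads entries of earlier rounds of total weight $Z^{O(m)}W(q)$. The remaining work, which includes enumerating all expansions, takes $Z^{O(B)}W(q)\chi^{\hgt(q)}\Gamma$ time.

Let $C(g,t)$ bound the time per unit of weight for heights at most $g$ and rounds at most $t$. Then
\[C(g,t)\le\ell^{O(1)}C(g-m,t)+Z^{O(m)}C(g,t-1)+Z^{O(B)}\chi^g\Gamma.\]
As $\ell^{O(1)}\le\chi^m/2$, induction gives $C(g,t)\le\chi^g\Gamma Z^{O(B+mt)}$. Finally, $L^3Z^{O(B+mT)}\le2^{L/\ell^5}$.
\end{proof}

\section{Approximation Scheme for One Peak}\label{sec:peak}
\begin{theorem}\label{thm:peak}
For accessible plain words $u,v$, there is a $(1+O(\eta))$-estimator of $\dyck(uv)$ with overhead $n^{o(1)}$.
\end{theorem}

In this section, $X$ and $Y$ consist of opening parentheses. The pairs of an alignment that join $X$ to $\rev Y$ are nested. Hence $\dyck(X\rev Y)$ is the length of a shortest grid path from $(0,0)$ to $(|X|,|Y|)$ with steps $(1,0)$, $(2,0)$, $(0,1)$, $(0,2)$, and $(1,1)$. Each step costs $1$, except that a diagonal step on equal letters is free. In particular, $\ED(X,Y)/2\le\dyck(X\rev Y)\le\ED(X,Y)$, where $\ED$ is the string edit distance.

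Grid distances do not decrease along a diagonal. Indeed, unless the last letters of $X$ and $Y$ are paired together, the type of one of them is irrelevant to the cost; we can then make the types agree and apply Lemma~\ref{lem:remove}. So the furthest-reaching method of Landau and Vishkin~\cite{LV} applies, as in~\cite{BO,FGKKPS}. It computes $\dyck(X\rev Y)$, or reports that it exceeds $k$, in $\tilde O(k^2)$ time.

\subsection{A Coarse Estimate}
We evaluate a variant of the tree distance of Andoni, Krauthgamer, and Onak~\cite{AKO}. Similar bounds appear in~\cite{BCFN,KMS}; the proof below needs only equality tests.

\begin{lemma}\label{lem:seed}
There is a $2^{O(\ell^2)}$-estimator of $\dyck(X\rev Y)$ with overhead $2^{O(L/\ell)}$.
\end{lemma}
\begin{proof}
Let $B_0=2^{\ell^2}$. Build a $B_0$-ary tree of intervals of $X$ of height $\lceil L/\ell^2\rceil$, with leaves of length at most $1$. Pad $Y$ on both sides with a fresh letter. At a leaf $I$, let $\tau(I,s)$ be $0$ if $X(I)=Y(I+s)$, and $1$ otherwise. At a node $I$ with children $J$, let
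\[\tau(I,s)=\min_{s'}\Bigl(2|s-s'|+\sum_J\tau(J,s')\Bigr).\]
Then $\tau(I,\cdot)$ is $2$-Lipschitz and vanishes exactly at equal factors. By induction, $\tau(I,s)\ge\ED(X(I),Y(I+s))$.

For an upper bound, give each inner node the shift at which an optimal edit script enters it. The shifts of a child and its parent differ by at most the script's cost inside the parent. A leaf mismatches at its parent's shift only if that cost is positive. So each layer contributes at most $2B_0\ED(X,Y)$. Therefore $\tau(\mathrm{root},0)+\bigl||X|-|Y|\bigr|$ is an $O(B_0L)$-approximation of $\ED(X,Y)$.

Let $\epsilon=L^{-2}$. For a node of height $j$, we give a $(1+O(\epsilon))^j$-estimator of $\tau=\tau(I,s)$. With budget $k$, it takes $\tilde O(1)+\min(\tau,k)B_0L^{O(j+1)}$ time. This proves the lemma. Let $\alpha\le2$ be the ratio for the children.

The procedure first tests equality, which also settles leaves. It then tries guesses $g=1,2,4,\ldots$ until one succeeds, or until a guess $g\ge k$ fails. For a guess $g$, all shifts $s'\in[s-g,s+g]$ start \emph{alive}, with counters $S(s')=0$. Let $t_{-1}=0$ and $t_i=(1+\epsilon)^i$. For $i=0,1,\ldots$, up to the first $t_i\ge8g$, do the following.
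\begin{enumerate}
\item Cut the range of shifts into windows of length $\epsilon t_i$. In each window with a live shift, choose one such shift $\hat s$.
\item Sample each child with probability $p_i=\min(1,t_i/(\epsilon^6g))$.
\item For each $\hat s$, estimate $\tau(J,\hat s)$ with budget $t_i$ for all sampled $J$. Count those $J$ for which the estimate is at least $(1-2\epsilon)t_i$ or the budget is exceeded. For $i=0$, instead count those that fail an equality test.
\item Add $(t_i-t_{i-1})/p_i$ times the count to each live counter in the window. Kill the shifts whose counters exceed $4g$.
\end{enumerate}
The guess fails if no shift survives. Otherwise, return the least value of $2|s-s'|+(1+3\epsilon)(S(s')+\epsilon g)$ over surviving $s'$.

Fix $s'$ and put $a_J=\tau(J,s')$. While $s'$ is alive, a sampled child is counted if $a_J\ge t_i$, and only if $\alpha a_J/(1-6\epsilon)\ge t_i$. So $S(s')$ lies between two sums of independent terms, in which each random term is at most $\epsilon^6g$. By Chernoff bounds, with probability $1-2^{-\Omega(L^2)}$, after each step $i$ we have
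\[\frac{1-\epsilon}{1+\epsilon}\sum_J\min(a_J,t_i)-\epsilon g\ \le\ S(s')\ \le\ (1+O(\epsilon))\,\alpha\sum_Ja_J+\epsilon g.\]
A surviving shift has all $a_J<8g$, so any returned value is at least $\tau$. If $\tau\le g$, the optimal shift survives. Hence the first successful guess has $g\le2\tau$. If the returned value exceeds $3g$, we treat the guess as failed; this cannot happen when $\tau\le g$. On a success, $\tau\le3g$, and we run once more with guess $4g\in[\tau,8\tau]$ and output that result. It lies between $\tau$ and $(1+O(\epsilon))\alpha\tau$.

For $i\ge1$, a live shift $\hat s$ satisfies $\sum_J\min(\tau(J,\hat s),t_i)=O(g)$. By a Chernoff bound, the sampled part of this sum is $O(t_i/\epsilon^6)$. There are $O(g/(\epsilon t_i))$ windows and $L^{O(1)}$ steps. So the recursive calls, each measured by the minimum of its value and its budget, have total size $gL^{O(1)}$. All other work takes $gB_0L^{O(1)}$ time.
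\end{proof}

\subsection{Refining the Estimate}
Build a binary tree of height $L$ over $X$, with leaves of length at most $1$. Let $X_I$ be the factor at node $I$. A \emph{box} is a triple $q=(I,y,y')$ with \emph{columns} $0\le y\le y'\le|Y|$. Put
\[E(q)=\dyck\bigl(X_I\rev{Y(y\dd y']}\bigr),\qquad z(q)=y'-y-|X_I|.\]
By \eqref{eq:gap}, $|z|\le2E$. A \emph{jump} between columns $y$ and $\tilde y$ costs $\lceil|y-\tilde y|/2\rceil$. For two boxes at one node, $\dist$ is the cost of the two jumps between corresponding columns. By Lemma~\ref{lem:remove}, $E$ is $1$-Lipschitz.

\begin{lemma}\label{lem:pass}
Let $1\le A\le2^{O(\ell^2)}$. An $A$-estimator $\hat E$ of $E$ with overhead $\chi^{\hgt}\Gamma$ yields a $(1+4\eta A)$-estimator with overhead $\chi^{\hgt}\Gamma\,2^{O(L/\ell^5)}$.
\end{lemma}
\begin{proof}
By the exact method, we may assume that $\hat E=E$ whenever $E\le L^4$. By deleting both words, we may assume that $\hat E\le E+B+1$ at heights below $m$.

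\medskip\noindent\emph{States and splits.}
Let $r(q)$ be the largest power of two not exceeding $\max(1,\hat E(q)/(AL^3))$. A box is a state if its columns are multiples of $r(q)$. This holds whenever they are multiples of a power of two that is at least $E(q)/L^3$. So rounding the columns turns any box $q$ into a state within distance $O(E(q)/L^3)$.

A split has fee $0$ and cuts $[y,y']$ at a column $y''$, giving two states. We allow $y''$ to be any multiple of $r(q)$ within $3\hat E(q)+1$ of $y+|X_{I_1}|$, where $I_1$ is the left child. There are $O(AL^3)$ splits, and their states have values $O(\hat E(q)+1)$.

\medskip\noindent\emph{Weights.}
A \emph{chain} for $q$ is a sequence of boxes whose nodes partition $X_I$ in order. Its jumps lead from $y$ to the first box, from each box to the next, and from the last box to $y'$. We claim that $E(q)$ is at most the total value of the boxes plus the cost of the jumps.

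To see this, concatenate the factors of $Y$ in the boxes. For a forward jump insert the skipped factor, and for a backward jump over $w$ insert $\rev w$. Each insertion raises the distance by at most the cost of its jump. The resulting word reduces to $Y(y\dd y']$ by cancelling adjacent letters $\rev aa$ of either orientation. Now apply Fact~\ref{fct:tri}.

Let $Q=\lceil\sqrt L\rceil$. For $0\le s<Q$, consider chains of \emph{states} at the descendants $s$ layers below $I$, or at the leaves if those are closer. Let $P_s(q)$ be the least total of their estimates $\hat E$ and jump costs. Following~\cite{OAI}, we average: $P=\frac1Q\sum_sP_s$.

Each $P_s$ is $1$-Lipschitz. Also $E\le P_s\le3AE$: cutting an optimal path at node boundaries at most doubles its cost, and the pieces can be rounded to states. Concatenating chains shows that any chain $p_1,\ldots,p_B$ of boxes $m$ layers below $q$ satisfies
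\begin{equation}\label{eq:sub}
P(q)\le\sum_iP(p_i)+\text{jumps}+\frac1Q\sum_{s<m}P_s(q).
\end{equation}

We can compute $\tilde P_s$ with $P_s\le\tilde P_s\le P_s+E/L^2$. In an optimal chain, a state with estimate at least $E(q)/2^{2Q}$ has its columns on a power-of-two grid of spacing $\Theta(\max(1,\hat E(q)/2^{4Q}))$. Any other state can be rounded to a state on this grid at an extra cost of $O(AE(q)/2^{2Q})$. All columns are within $O(AE(q))$ of the diagonal through the start of $q$. So a dynamic program over $2^{O(Q)}$ boxes, estimated with budget $O(A\hat E(q)+1)$, suffices.

Let $\tilde P$ be the average of the $\tilde P_s$. Set $W=\max(1,\tilde P)$ and $U=\min(\hat E,\tilde P)$. These satisfy the inequalities required before Definition~\ref{def:sys}. Since $W\le4AE+1$, any neighbor $q'$ of $q$ has $r(q')=\Omega(W(q)/(A^2L^3))$. This gives (S1). Basic operations take $W\chi^{\hgt}\Gamma\,2^{O(Q)}$ time.

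\medskip\noindent\emph{Straight expansions.}
Put $W=W(q)$ and $\beta=z(q)/W$. An expansion of $q$ is straight if $W\ge L^4$, $|\beta|\le2(1-\eta)$, $\frac1Q\sum_{s<m}\tilde P_s(q)\le\theta W$, and
\[\Bigl|\sum_iW(w_i)-W\Bigr|+\sum_i|z(w_i)-\beta W(w_i)|\le\theta W.\]
Its coordinates are the columns $y_0,\ldots,y_B$ that delimit its leaves. Condition (S2) is immediate.

For (S3), take two straight expansions and indices $i<k$. Let $S$ and $S'$ be the total weights of their leaves numbered $i+1,\ldots,k$. Replace these leaves of the first expansion by those of the second and apply \eqref{eq:sub}; then exchange the roles. This gives
\[|S-S'|\le(e_i+e_k)/2+O(\theta W).\]
Straightness also gives
\[e_k\le e_i+|\beta'|\,|S-S'|+|\beta-\beta'|\,S+O(\theta W).\]
Here $|\beta'|\le2(1-\eta)$ and $|\beta-\beta'|=O(D/W+1/L)$. Hence $\eta e_k=O(e_i+DS/W)$. The cases $i=0$ and $i=k-1$ are the first two bounds of (S3). The third holds by the definition of $\dist$.

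\medskip\noindent\emph{A good plan.}
Let the queried box have value $E_0>L^4$. Round its columns down to multiples of the least power of two that is at least $4E_0/L^3$. The result is the root of the plan.

Split a state $q$ where an optimal path crosses the middle row. Round this column to a multiple of the least power of two that is at least $\max(1,2E(q)/L^3)$, and clamp it to $[y,y']$. The total value grows by $O(1+E(q)/L^3)$. Keep expanding while $U>(1+2\eta A)E$. By our initial assumptions, an expanded state has $E>L^4$ and height at least $m$. An expansion therefore multiplies the total value by at most $1+L^{-2}$. It follows that all boxes produced are states and all splits are allowed.

Let $\omega(q)$ be the total value of the unexpanded states below $q$. Then $E(q)\le\omega(q)\le(1+2/L)E(q)$, and the price is at most $(1+2\eta A)\omega(\mathrm{root})$.

Apply Lemma~\ref{lem:dev} to $z/2$ with $\xi=0$. Apply it also to $P/(3A)$ with $\xi=m/Q$, as \eqref{eq:sub} permits. In both cases the deviations sum to at most $L^{0.8}\omega(\mathrm{root})$.

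An expanded state has $W>(1+2\eta A)E$. So it has $|\beta|\le2(1-\eta)$ and $A\omega\lesssim W$, and it meets the first three conditions for straightness. If both of its deviations are at most $B^{-8}\omega$, it meets the fourth as well. Since $W\le4A\omega$ at expanded states, those that are not expanded straight have total weight $O(AB^8L^{0.8})\omega(\mathrm{root})$. The plan is thus $4A\omega(\mathrm{root})$-good.

The algorithm tries all power-of-two roundings of the query with spacing at most its estimate $\hat E$. For each that is a state, it applies Proposition~\ref{prp:rec} and adds the distance to the query. The least result lies between $E_0$ and $(1+4\eta A)E_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:peak}]
Write $u=CX$ and $v=\rev YC'$, with $C$ closing and $C'$ opening. Start with Lemma~\ref{lem:seed} and apply Lemma~\ref{lem:pass} $O(\ell^2)$ times. This gives a $(1+O(\eta))$-estimator of $\dyck(X\rev Y)$ with overhead $\chi^L2^{O(L/\ell)}=n^{o(1)}$. By Lemma~\ref{lem:ends}, this suffices if $\dyck(uv)>L$.

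If $\dyck(uv)\le L$, then at most $2L$ letters lie outside the outermost pair joining $X$ to $\rev Y$ in an optimal alignment. (If there is no such pair, then $|uv|\le 2L$.) Try all choices of these outer letters. Evaluate them by the standard cubic dynamic program, and the inner word by the exact method. This finds $\dyck(uv)$ in polylogarithmic time.
\end{proof}

\section{Approximation Scheme for Two Covered Words}\label{sec:two}
A \emph{token} is an auxiliary letter that is ignored by $\dyck$ and by heights. Let $\mu(w)$ count the tokens of $w$. Plain words and cores have no tokens.

\begin{definition}
A word is \emph{covered} if no opening parenthesis is directly followed by a closing one, and $\dyck(w)\le\mu(w)$ holds for each of its balanced factors $w$.
\end{definition}

A covered word $w$ has $O(\mu(w)+1)$ runs, and its factors and $\rev w$ are covered. From now on, let $E(w)=\dyck(w)+\mu(w)$. For covered $w$, Lemma~\ref{lem:remove} gives
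\begin{equation}\label{eq:core}
E(u\,\core(w)\,v)\le E(uwv)\le E(u\,\core(w)\,v)+2\mu(w).
\end{equation}
For positions $a,b$ of a covered word that enclose a factor $w$, let $\delta(a,b)=2\mu(w)+\gap(w)$. This is a pseudometric. Inserting or deleting $w$ changes $E$ by at most $\delta(a,b)$.

\subsection{Rounding Cuts}
Cut a covered word after every token. The pieces are its \emph{atoms}; each is plain apart from its final token. For a power of two $r$, group the atoms into \emph{$r$-cells} of $r$ consecutive atoms. The boundaries of these cells are the \emph{$r$-grid points}.

A position of a cell is \emph{low} if its height is minimal on the prefix or on the suffix of the cell that it delimits. Every other position lies strictly inside a \emph{petal}, a balanced factor between two consecutive low positions. A petal has distance at most $r$.

Let $\N_1$ contain all positions. For $r>1$, let $\N_r$ contain the $r$-grid points and, in each $r$-cell, the following positions when they exist:
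\begin{itemize}
\item for each multiple $y$ of $r$ not above the height of the cell's left end, the first position of height $y$;
\item for each multiple $y$ of $r$ not above the height of its right end, the last position of height $y$.
\end{itemize}
These points are low, and $\N_{2r}\subseteq\N_r$. Within a range of $k$ tokens and $k$ heights, there are $O((k/r+1)^2)$ of them. The heights of the low positions of a cell first fall and then rise. So two low positions with no point of $\N_r$ strictly between them enclose a factor of gap at most $2r$, and hence of distance at most $3r$.

\begin{lemma}\label{lem:round}
Let $w$ be a factor of a covered word, or a concatenation of two such factors, with all ends in $\N_r$. Let $k\ge\max(r,\dyck(w))$. Put $\Delta=\sqrt{rk}$ if $r>1$, and $\Delta=0$ if $r=1$. Then $w$ has an alignment $\M$ of cost at most $\dyck(w)+8\Delta$ with the following property.

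Cut $w$ at $t\ge1$ positions, and group the pieces into words so that no pair of $\M$ joins different words. If every cut moves to the nearest point of $\N_r$ at or before it, then the resulting words have total value $E$ at most $E(w)+O(t\Delta)$.
\end{lemma}
\begin{proof}
Assume that $r>1$, and start with an optimal alignment. By Lemma~\ref{lem:pack}, at most $4k/\Delta$ petals have $\partial>\Delta$. Remove each of them by Lemma~\ref{lem:remove}, and put it back with an optimal alignment of its own. This costs at most $2r$ per petal, and $8\Delta$ in total. Now all petals have $\partial\le\Delta$.

First move each cut that is inside a petal to the petal's left end. A pair that now joins different words has exactly one letter in one of these petals. Unmatching all such pairs costs at most $2t\Delta$. Then move the cuts to $\N_r$, from left to right. Each move transfers a factor of distance at most $3r$, and so costs at most $6r$. The total number of tokens is unchanged.
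\end{proof}

\subsection{Aligning the Two Words}
\begin{proposition}\label{prp:two}
Let $X,Y$ be accessible covered words. Suppose that $E$ has an $\alpha$-estimator on the factors of $X$ and of $Y$, with $1\le\alpha\le3/2$ and overhead $\Gamma$. Then $E(XY)$ has a $(1+O(\eta))\alpha$-estimator with overhead $\Gamma n^{o(1)}$.
\end{proposition}

We use one construction twice. In the \emph{first case}, $Y$ is plain. The \emph{second case} is the general one, and it calls the first.

\paragraph{States.}
Build a binary tree over the atoms of $X$, padded with empty leaves. Its height is the least sufficient multiple of $m$. A node $I$ has $|I|$ leaves and spans a factor $X_I$. Let $r_I$ be the largest power of two not exceeding $\max(1,|I|/L^6)$.

A \emph{box} at $I$ is a pair $(u,v)$ of factors of $X_I$ and of $Y$, with ends in the sets $\N_{r_I}$ of these two words. Its value is $E(uv)$, and its weight is $W=8|I|/\eta$. The distance between two boxes is the sum of $\delta$ over their four corresponding ends.

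In the first case, let $U$ be $2\mu(u)$ plus the estimate of $E(\core(u)\,v)$ from Theorem~\ref{thm:peak}. In the second case, estimate $E(\core(u)\,v)=E(\rev v\,\rev{\core(u)})$ and $E(u\,\core(v))$ by the first case. Add $2\mu(u)$ and $2\mu(v)$, respectively, and let $U$ be the smaller result. At a leaf, $u$ and $\core(u)$ differ only in a token, so we add $\mu(u)$ instead of $2\mu(u)$. By \eqref{eq:core}, for some $\alpha'=(1+O(\eta))\alpha\le2$,
\begin{equation}\label{eq:U}
E\le U\le\alpha'E+2\mu(u)\le4E.
\end{equation}
In the second case, also $U\le\alpha'E+2\mu(v)$. At leaves, $U\le\alpha'E$. The states are the boxes with $U\le L|I|$.

\paragraph{Splits.}
If $u$ lies within one child of $I$, the only split passes $(u,v)$ to that child and an empty box to the other, with fee $0$. Otherwise, let $p$ be the boundary between the children. A split writes $u=u_1wu_2$ and $v=v_2v_1$, with the three cuts in $\N_{r_I}$ and with $p$ between the ends of $w$. Its boxes are $(u_1,v_1)$ and $(u_2,v_2)$. We call $w$ its \emph{loop}. The fee is the given estimate of $E(w)$.

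We list the splits whose boxes are states and whose loop has gap at most $L|I|$. By \eqref{eq:gap}, both ends of the loop then have height within $O(L|I|)$ of the minimum of $h$ on the part of $u$ after $p$. This also fixes the height of the cut in $v$ up to $O(L|I|)$. So there are $L^{O(1)}$ splits, and likewise $L^{O(1)}$ neighbors. Thus (S1) holds.

\paragraph{Straight expansions.}
For a position $b$ of $Y$, let $\psi(b)=b$ in the first case. In the second case, let $\psi(b)=6\mu(Y(0\dd b])/\eta-h(b)$. In both cases $|\psi(b)-\psi(b')|\lesssim\delta(b,b')$.

Let $|I|\ge B^{20}$, and consider an expansion of $(u,v)$ with leaves $w_i=(X(a_i^-\dd a_i^+],\,Y(b_i\dd b_{i-1}])$. Let $\hat a_0$ and $\hat a_B$ be the ends of $u$. For $0<i<B$, the $i$th \emph{window} consists of the first $B^{-9}|I|$ atoms of the node of $w_{i+1}$. Let $\hat a_i$ be its first position of minimum height; this depends only on $I$ and $i$. The coordinates are $y_i=h(\hat a_i)+\psi(b_i)$.

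The expansion is straight if it satisfies (S2) and, for all $0<i<B$:
\begin{enumerate}[label=(\alph*)]
\item $a_i^+$ and $a_{i+1}^-$ are within $\delta$-distance $\theta|I|$ of $\hat a_i$;
\item $|y_i-y_0-\frac iB(y_B-y_0)|\le\theta|I|$;
\item in the second case, $\mu(Y(b_B\dd b_i])\ge|I|/B^2$, and every position $c\in[b_B,b_i]$ satisfies
\[h(c)\ge h(b_i)-2\mu(Y(c\dd b_i])/\eta-\theta|I|.\]
\end{enumerate}
All basic operations take $W\Gamma n^{o(1)}$ time, since they involve only $|I|L^{O(1)}$ runs.

\begin{lemma}
Condition (S3) holds.
\end{lemma}
\begin{proof}
We have $e_0,e_B\lesssim D+\theta W$ and $W(w_i)=W/B$. So (b) gives the first two bounds.

For the third, let $0<i<B$ and suppose that $b_i\le b'_i$. In the first case, $\delta(b_i,b_i')=|y_i-y_i'|$. In the second case, $D<|I|/B^2$ gives $b_i\ge b'_B$. Hence (c) for $b_i'$ applies on all of $[b_i,b_i']$. With $\mu=\mu(Y(b_i\dd b_i'])$, it gives
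\[\delta(b_i,b_i')\le2\mu+h(b_i)-h(b_i')+4\mu/\eta+2\theta|I|\le|y_i-y_i'|+2\theta|I|.\]
Together with (a), this bounds the distances between all ends of the leaves, except the four that they share with the root. Those contribute $D$, and only for $i\in\{1,B\}$.
\end{proof}

\begin{lemma}\label{lem:plan}
If the root box $(X,Y)$ is a state, then it has an $O(E(XY)/\eta)$-good plan of price at most $(1+O(\eta))\alpha E(XY)$. Otherwise, its bound $U$ is at most $(1+O(\eta))\alpha E(XY)$.
\end{lemma}
\begin{proof}
\emph{A tree of splits.} We first split boxes all the way down to the leaves, whether or not they are states. Suppose that $u$ is not within one child. Take the alignment of $uv$ from Lemma~\ref{lem:round} with $k=E(uv)+|I|$. Let $a_2$ minimize the depth on the part of $u$ from $p$ on. Let $a_1\le p$ be the last position of $u$ of that depth, and let $b$ be the first position of $v$ of that depth.

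No pair joins different words among $u_1v_1$, $w$, and $u_2v_2$, as defined by these three cuts. Rounding the cuts gives a split that raises the total value by $O((E(uv)+|I|)/L^3)$. Here $|I|\le2\mu(X_I)$, since every leaf of the left child holds a token.

Let $\omega$ of a box be the total value of the leaves and loops below it, and let $\omega=E$ for a loop. Then $E\le\omega$, and $\omega(\mathrm{root})\le(1+1/L)E(XY)$.

Group the splits into expansions. Stop at a box if it is at a leaf, if $\mu(u)\le\eta\omega$, or, in the second case, if $\mu(v)\le\eta\omega$. Such a box has $U\le(\alpha'+2\eta)\omega$, which gives the claimed price. An expanded box has $\omega<|I|/\eta$. By \eqref{eq:U} it satisfies $U\le W$, all boxes of its expansion are states, and all the splits are listed. In particular, a root that is not a state is a stopping box, which proves the second claim.

\medskip\noindent\emph{Regular boxes.}
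The \emph{pieces} of a box are its descendants $10m$ layers below, together with the loops in between. For a box, let $f$ be the increase of $h$ over $u$ minus the increase of $\psi$ over $v$. For a loop, use the same definition with $u=w$ and $v$ empty. By \eqref{eq:gap}, $|f|\le6\omega/\eta$. The functions $\mu(u)$, $\mu(v)$, and $\eta f/6$ are additive over pieces.

Call an expanded box \emph{regular} if all of the following hold:
\begin{enumerate}[label=(\roman*)]
\item $|I|\ge B^{20}$;
\item $\mu(u)\ge(1-B^{-9})|I|$;
\item the loops among its pieces have total value at most $B^{-20}\omega$;
\item each of the three functions has deviation at most $B^{-20}\omega$ over its pieces.
\end{enumerate}
We bound the total of $|I|$ over the irregular expanded boxes. Those violating (i) lie on $20$ levels and contribute $O(B\mu(X))$.

Suppose that a box violates (ii). On each level, one node contains the end of $X$, and these nodes contribute $O(B\mu(X))$ in all. For any other node, the missing tokens lie in the at most two loops adjacent to $u$. Charge the larger of them. A loop with $t$ tokens is charged by at most two nodes per level, each with $|I|\le2B^9t$. The total is $O(B^9\mu(X))$.

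The remaining boxes have $|I|\le2\omega$. A loop is a piece of at most $10$ of them, so violations of (iii) contribute $O(B^{20})\omega(\mathrm{root})$. For (iv), apply Lemma~\ref{lem:dev} to each residue class of levels modulo $10$. The contribution is $O(B^{20}\sqrt L)\omega(\mathrm{root})$.

Hence the plan is $(16\,\omega(\mathrm{root})/\eta)$-good, provided that the expansions of regular boxes are straight.

\medskip\noindent\emph{Regular boxes are straight.}
Fix a regular box, so $|I|/2\le\omega<|I|/\eta$. Consecutive pieces combine into a pair $(u',v')$. If $\omega'$ is their total, then $E(u'v')\le\omega'$. By (iv) and the stopping rule,
\begin{equation}\label{eq:run}
\omega'\le(\mu(u')+B^{-20}\omega)/\eta,
\end{equation}
and in the second case the same holds with $\mu(v')$. In particular, each piece has $\omega'\lesssim B^{-10}|I|$. By \eqref{eq:gap}, heights in $u'$ are at most $2\omega'$ below the height of its left end. Likewise, heights in $v'$ are at most $2\omega'$ below the height of its right end.

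By (ii) and (iii), the positions $a_i^+$ and $a_{i+1}^-$ are the ends of a loop of value at most $B^{-19}|I|$. So $a_{i+1}^-$ lies in the $i$th window. The rest of that window is covered by consecutive pieces starting at $a_{i+1}^-$, and by \eqref{eq:run} they have $\omega'\lesssim B^{-9}|I|$. Thus $h(a_{i+1}^-)-h(\hat a_i)\lesssim B^{-9}|I|$, which proves (a).

The pieces before $a_i^+$ hold an $i/B\pm O(B^{-9})$ fraction of the tokens of $u$. By (iv), they hold the same fraction of $\omega$, up to $O(B^{-9})$. Applying (iv) to $f$ gives (b). Each leaf holds between $1/(2B)$ and $2/B$ of $\omega$. With \eqref{eq:U} and (iii), this gives (S2). With (iv) for $\mu(v)$, it gives the first part of (c).

Finally, cover $Y(c\dd b_i]$ by the fewest consecutive pieces starting at the cut $b_i$. Apply \eqref{eq:run} to all but the last of them. This gives $\omega'\le\mu(Y(c\dd b_i])/\eta+\theta|I|/2$, which proves the second part of (c).
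\end{proof}

\begin{proof}[Proof of Proposition~\ref{prp:two}]
Given a budget $k$, first check that $\mu(XY)\le k$, and compute $U$ at the root with budget $k$. If either step fails, then $E(XY)>k$ by \eqref{eq:core}. If the root is not a state, return $U$. Otherwise apply Proposition~\ref{prp:rec} to the root, which has weight $O(Bk/\eta)$. Lemma~\ref{lem:plan} gives the ratio.
\end{proof}

\section{Approximation Scheme for Arbitrary Words}\label{sec:all}
\subsection{Dynamic Program}
\begin{proposition}\label{prp:oracle}
Let $x$ be an accessible covered word with $K\le n^2$ tokens. After $(K+1)n^{o(1)}$ preprocessing time, we can approximate $E(w)$ from above within a factor $1+O(\eta\ell)$, for any factor $w$, in $(\mu(w)+1)n^{o(1)}$ time.
\end{proposition}
\begin{proof}
Factors of a single atom are evaluated exactly. For $k=1,2,4,\ldots$ in turn, we prepare for factors with $k/2<\mu(w)\le k$. Let $R=2^{\lceil L/\ell\rceil}$, $\kappa=\max(1,k/R)$, and $r=\max(1,k/R^3)$. Let $\alpha$ be the ratio already available for factors of $\kappa$-cells. We achieve the ratio $(1+O(\eta))\alpha$. This loss occurs $O(\ell)$ times in succession, which gives the claimed ratio.

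\medskip\noindent\emph{Preprocessing.}
Consider each union of at most two consecutive $k$-cells. Call a point of $\N_r$ in it a \emph{portal} if its height is within $Lk$ of the height of an $r$-grid point, or of the minimum height of an $r$-cell, in this union. There are $R^{O(1)}$ portals.

Take all portals $a\le a'\le b'\le b$ such that $x(a\dd a']$ and $x(b'\dd b]$ each lie in a $\kappa$-cell. Estimate $E(x(a\dd a']\,x(b'\dd b])$ by Proposition~\ref{prp:two} with budget $Lk$. Call the result $S(a,a',b',b)$, and let it be infinite if the budget is exceeded. Starting from $D(a,a)=0$, compute for all portals $a<b$
\[D(a,b)=\min\begin{cases}D(a,c)+D(c,b)&\text{for portals }a<c<b,\\ S(a,a',b',b)+D(a',b')&\text{for }(a',b')\ne(a,b).\end{cases}\]
Then $D(a,b)\ge E(x(a\dd b])$.

\medskip\noindent\emph{Queries.}
Let $w=x(a\dd b]$. If $\gap(w)\ge k/\eta$, return $\dyck(\core(w))+2\mu(w)$. This has ratio $1+O(\eta)$ by \eqref{eq:gap} and \eqref{eq:core}. Otherwise $E(w)=O(k/\eta)$. Let $p$ and $p'$ be the first and last $r$-grid points in $[a,b]$.

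If $r>1$, move $a$ to a position of minimum height in $[a,p]$, and $b$ to one in $[p',b]$. The removed factors have at most $r$ tokens each. Their cores consist of closing and of opening parentheses, respectively. By \eqref{eq:core} and Lemma~\ref{lem:ends}, $E$ drops by half the sum of their gaps, up to $O(r)$. The new ends are low, so moving them to $\N_r$ changes $E$ by another $O(r)$. We add these corrections to the answer, and may now assume that $a,b\in\N_r$.

For all portals $a'\in[a,p]$ and $b'\in[p',b]$, bound $E(x(a\dd a']\,x(b'\dd b])$ by applying Theorem~\ref{thm:peak} to the two cores. By \eqref{eq:core}, passing to the cores loses $O(r)$; if $r=1$, it loses nothing, as we just add the number of tokens. Add $D(a',b')$, and return the minimum.

A query takes $kn^{o(1)}$ time and makes no further factor queries. So the overheads do not compound across scales, and the preprocessing takes $(K+1)n^{o(1)}$ time.

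\medskip\noindent\emph{Correctness.}
Take the alignment of $w$ from Lemma~\ref{lem:round}. Call an interval \emph{closed} if no pair leaves it. A closed interval $[c,c']$ that contains grid points $p_1\le p_2$ can be decomposed as follows. Let $e$ minimize the depth on $[p_1,p_2]$. Let $c_1$ be the last position of that depth in $[c,p_1]$, and $c_2$ the first in $[p_2,c']$. We obtain the word $x(c\dd c_1]\,x(c_2\dd c']$ and the closed intervals $[c_1,e]$ and $[e,c_2]$.

Decompose $[a,b]$ using $p$ and $p'$. Then decompose each resulting interval using the first and last $\kappa$-grid points in its interior, until there are none. Each such step uses up a grid point or divides the interior grid points into two nonempty sets. So there are $O(R)$ cuts. Rounding them raises the total value by $O(R\sqrt{rk/\eta})=O(\eta k)$ if $r>1$, and not at all if $r=1$.

It remains to see that the rounded cuts are portals. The depth of each cut is the minimum depth between two $r$-grid points. Also $|H-h|=O(k/\eta)$ in $w$, by Lemma~\ref{lem:pack}. So the height of the cut is within $O(k/\eta)$ of the minimum height between those grid points. If the cut lies inside a petal, then one end of the petal has at least its depth. Rounding therefore changes its height by only $O(k/\eta)$.

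The rounded decomposition is thus among those considered by the query and the table $D$. All its words have value at most $Lk$, and $E(w)=\Omega(k)$. The ratio $(1+O(\eta))\alpha$ follows.
\end{proof}

\subsection{Placing the Tokens}
A word without tokens is \emph{reduced} if no opening parenthesis is directly followed by the closing one of the same type. Cancelling such a pair preserves $\dyck$, by Lemma~\ref{lem:remove}.

\begin{proposition}\label{prp:main}
Given an accessible reduced word $x$ with $|x|\le n$ and $\dyck(x)=d$, we can compute a value between $d$ and $(1+O(\ell^{-3}))d$ in $(d+1)n^{o(1)}$ time.
\end{proposition}
\begin{proof}
A \emph{peak} is an opening parenthesis directly followed by a closing one. Each peak is a balanced factor of distance $1$, so Lemma~\ref{lem:pack} bounds their number by $6d$. If there is none, then $x$ is plain and we know $d$.

Consider the nonempty balanced factors that are not concatenations of two nonempty balanced factors. They form a forest under inclusion. Group together those that contain the same peaks, and call the largest member of each group a \emph{stem}. The $O(d)$ stems form a forest, which a stack scan of the runs constructs. Decompose it into heavy paths. We will put tokens only in the middle of peaks.

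\medskip\noindent\emph{A first covering.}
This step follows the heavy-path reduction of~\cite{DGHKS}. Let $w_\pi$ be the top stem of a heavy path $\pi$. Deleting the stems that hang off $\pi$ leaves a word $w'_\pi$ with one peak. Estimate $\dyck(w_\pi')$ by Theorem~\ref{thm:peak}, doubling the budget as needed. Put six times that many tokens in the peak at the bottom of $\pi$.

Take a factor grouped with a stem on $\pi$, and delete its hanging stems. What remains is a balanced factor of $w'_\pi$, so by Lemma~\ref{lem:pack} these tokens pay for it. By induction, the whole word is covered.

Lemmas~\ref{lem:pack} and~\ref{lem:remove} give $\dyck(w_\pi')\le7\,\dyck(w_\pi)$. The stems $w_\pi$ with a given number of light edges above them are disjoint, so their distances sum to at most $6d$. We have therefore used $K=O(dL)$ tokens.

\medskip\noindent\emph{Using fewer tokens.}
Given a covering with $K$ tokens, apply Proposition~\ref{prp:oracle} and subtract $\mu(w)$ from its answers. This gives values $e(w)$ with
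\begin{equation}\label{eq:e}
\dyck(w)\le e(w)\le\dyck(w)+\xi(\dyck(w)+\mu(w)),\qquad\xi=O(\ell^{-3}).
\end{equation}
For each heavy path and each power of two $t\le2^L$, define a stem $w_t$ as follows. If the top stem has $e\le t$, it is $w_t$. Otherwise, if the bottom stem has $e>t$, leave $w_t$ undefined. Otherwise, use binary search to find a stem $w_t$ with $e\le t$ whose parent has $e>t$. Each token lies in $O(L)$ stems $w_\pi$, so these searches take $Kn^{o(1)}$ time in total.

For a stem $w$ on the path, let $t$ be least with $w\subseteq w_t$, and put $b(w)=6t$. By Lemma~\ref{lem:pack}, every balanced factor of $w$ has distance at most $b(w)$. If $t>1$, then $w$ contains a stem with $e>t/2$. So \eqref{eq:e} and Lemma~\ref{lem:pack} give
\[b(w)\le144\,\dyck(w)+12\xi\mu(w).\]
This also holds for $t=1$, because $\dyck(w)\ge1$.

Now remove all tokens. Process the stems bottom-up, adding tokens to a peak of each stem $w$ until $w$ holds at least $b(w)$ of them. The result is covered. Its number of tokens is the sum of $b(w)$ over the topmost stems that received any. These stems are disjoint, so the sum is at most $864d+12\xi K$.

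After $\ell$ repetitions, $K=O(d)$. We return $e(x)$, which is accurate enough by \eqref{eq:e}.
\end{proof}

\subsection{Proofs of Theorems~\ref{thm:static} and~\ref{thm:dynamic}}
\begin{proof}[Proof of Theorem~\ref{thm:static}]
In $O(n)$ time, reduce $x$ with a stack, and compute its runs and prefix fingerprints. Then apply Proposition~\ref{prp:main}. Its running time is $O(n)$ if $d\le\sqrt n$, and $d^{1+o(1)}$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dynamic}]
Keep $x$ in a balanced search tree. Each node stores the reduced form of its factor as a persistent balanced tree, augmented with fingerprints and run counts. To combine reduced words $u$ and $v$, find by binary search the longest suffix $w$ of $u$ that consists of opening parentheses and for which $\rev w$ is a prefix of $v$. Cancel $w\rev w$ and concatenate. An update thus takes polylogarithmic worst-case time. Any version of the root can be made accessible in $\tilde O(d+1)$ time, as it has $O(d+1)$ runs.

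Let $\epsilon=\ell^{-2}$. The reported value $\tilde d$ is the last completed estimate plus the number of updates since the version that it describes. An update changes $\dyck(x)$ by at most $1$, so $\tilde d\ge\dyck(x)$.

Divide the updates into phases. At the first update of a phase, keep the current version of the root, and let the phase last $1+\lfloor\epsilon\tilde d\rfloor$ updates. Spread a run of Proposition~\ref{prp:main} on this version evenly over the phase, stopping it if it exceeds its time bound of $(\tilde d+1)n^{o(1)}$. This costs $n^{o(1)}$ per update.

At any moment, the number of updates since the version described is at most the sum of $\lfloor\epsilon\tilde d\rfloor$ over the current phase and the previous one. By induction over the phases, this is $O(\epsilon)\dyck(x)$, and the reported value is at most $(1+O(\epsilon))\dyck(x)$.
\end{proof}

\end{document}
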